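\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,mathtools}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{openquestion}[theorem]{Open Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hc}[1]{\mathcal{H}^{#1}_\infty}
\newcommand{\nstar}[1]{\|#1\|_{BMO^\beta_*(Q_0)}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\dist}{\operatorname{dist}}

\title[A dimension-free John--Nirenberg inequality]{A dimension-free John--Nirenberg inequality for functions of bounded $\beta$-dimensional mean oscillation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that there is an absolute constant $c>0$ such that, for every $d\in\mathbb{N}$ and $\beta\in(0,d]$, functions of bounded $\beta$-dimensional mean oscillation in a cube $Q_0\subset\R^d$ satisfy
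\begin{align*}
\Hc{\beta,Q}\left(\{x\in Q:|u(x)-c_Q|>t\}\right)\leq 2\,l(Q)^\beta\exp\left(-ct/\nstar{u}\right).
\end{align*}
Here $\Hc{\beta,Q}$ is the dyadic Hausdorff content adapted to $Q$, which is also used to define the semi-norm. The exponent is of optimal order for every $\beta$ and $d$. The case $\beta=d$ shows that the classical John--Nirenberg inequality on cubes holds with constants independent of the dimension. This answers a question of Cwikel, Sagher, and Shvartsman and improves Wik's exponent of order $d^{-1/2}$. The proof combines a square function estimate along a random chain of grids with the logarithmic Sobolev inequality.
\end{abstract}

\maketitle

\section{Introduction}
Let $Q_0\subset\R^d$ be a cube, write $u_Q$ for the average of $u$ over a subcube $Q$, and set $\|u\|_{BMO(Q_0)}\vcentcolon=\sup_{Q\subset Q_0}|Q|^{-1}\int_Q|u-u_Q|\,dx$. The inequality of F. John and L. Nirenberg \cite{JN} reads
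\begin{align}\label{jn}
|\{x\in Q:|u(x)-u_Q|>t\}|\leq C|Q|\exp\left(-ct/\|u\|_{BMO(Q_0)}\right).
\end{align}
Since a dyadic cube has $2^d$ children, the usual stopping time argument gives an exponent $c$ of order $2^{-d}$. I. Wik \cite{Wik} improved this to order $d^{-1/2}$, which to our knowledge is the best previous bound, and L. Slavin and P. Zatitskii \cite{SZ} obtained the same order for balls. Both papers contain dimension-free inequalities for other semi-norms, built respectively from rectangles with side ratios at most two and from the heat or Poisson semigroup. The question of whether \eqref{jn} itself holds with absolute constants was studied by M. Cwikel, Y. Sagher, and P. Shvartsman \cite{CSS}, and is Question J-N in \cite{Cwikel}.

Y.-W. Chen and D. Spector \cite{CS} extended \eqref{jn} to sets of dimension $\beta\in(0,d]$. To describe their result, let $\mathcal{D}(Q)$ be the family of dyadic subcubes of a cube $Q$ of side length $l(Q)$, and for $E\subset Q$ let
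\begin{align*}
\Hc{\beta,Q}(E)\vcentcolon=\inf\Big\{\sum_i l(Q_i)^\beta:E\subset\bigcup_iQ_i,\ Q_i\in\mathcal{D}(Q)\Big\}.
\end{align*}
With the Choquet integral $\int_Qf\,d\Hc{\beta,Q}\vcentcolon=\int_0^\infty\Hc{\beta,Q}(\{x\in Q:f(x)>t\})\,dt$, they introduce the semi-norm
\begin{align*}
\nstar{u}\vcentcolon=\sup_{Q\subset Q_0}\inf_{b\in\R}\frac{1}{l(Q)^\beta}\int_Q|u-b|\,d\Hc{\beta,Q},
\end{align*}
where the supremum runs over all subcubes parallel to $Q_0$. For quasicontinuous $u$ they prove exponential decay of the content of the level sets, with an exponent of order $2^{-\beta}$ at best \cite[Lemma 4.2]{CS}. Their main result \cite[Theorem 1.3]{CS} is the same inequality written in terms of the spherical content $\Hc{\beta}$, which is equivalent to $\Hc{\beta,Q}$ up to constants depending on $\beta$ and $d$. R. Basak, Y.-W. Chen, P. Roychowdhury, and D. Spector \cite{BCRS} later treated general gauges, as well as doubling capacities with a packing property; see \cite{HZZ} for weighted versions. The arguments of \cite{CS,BCRS} rest on a Calder\'on--Zygmund decomposition, through which the doubling constant enters the exponent.

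Our main result removes all dependence on $\beta$ and $d$.

\begin{theorem}\label{main}
There is an absolute constant $c>0$ with the following property. Let $d\in\mathbb{N}$, $\beta\in(0,d]$, and let $u:Q_0\subset\R^d\to\R$ be Lebesgue measurable with $0<\nstar{u}<+\infty$. Then
\begin{align}\label{main_ineq}
\Hc{\beta,Q}\left(\{x\in Q:|u(x)-c_Q|>t\}\right)\leq2\,l(Q)^\beta\exp\left(-ct/\nstar{u}\right)
\end{align}
for every $t>0$, every subcube $Q\subset Q_0$, and every $c_Q\in\R$ such that
\begin{align}\label{cQ}
\int_Q|u-c_Q|\,d\Hc{\beta,Q}\leq2\,l(Q)^\beta\nstar{u}.
\end{align}
\end{theorem}

Quasicontinuous functions are measurable, so Theorem \ref{main} contains \cite[Theorem 1.3]{CS}. The case $\beta=d$ answers Question J-N in the affirmative:

\begin{corollary}\label{classical}
The inequality \eqref{jn} holds in every dimension with $C=2$ and an absolute constant $c>0$.
\end{corollary}

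One also obtains uniform versions of \cite[Corollaries 1.4 and 1.5]{CS}:

\begin{corollary}\label{integrability}
In the setting of Theorem \ref{main}, for every $p\geq1$,
\begin{align*}
\frac{1}{l(Q)^\beta}\int_Q\exp\Big(\frac{c\,|u-c_Q|}{2\nstar{u}}\Big)\,d\Hc{\beta,Q}&\leq3,\\
\Big(\frac{1}{l(Q)^\beta}\int_Q|u-c_Q|^p\,d\Hc{\beta,Q}\Big)^{1/p}&\leq\frac{2p}{c}\nstar{u}.
\end{align*}
\end{corollary}

In fact no integrability of $u$ is needed. We deduce Theorem \ref{main} from the following result, whose hypothesis is of the type considered for the Lebesgue measure by F. John \cite{John} and J.-O. Str\"omberg \cite{Stromberg}.

\begin{theorem}\label{stromberg}
There are absolute constants $s,c_0>0$ with the following property. Let $d\in\mathbb{N}$, $\beta\in(0,d]$, $\lambda>0$, and let $u$ be Lebesgue measurable on a cube $Q\subset\R^d$. Suppose that for every subcube $R\subset Q$ there is $c_R\in\R$ with
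\begin{align}\label{js}
\Hc{\beta,R}\left(\{x\in R:|u(x)-c_R|>\lambda\}\right)\leq s\,l(R)^\beta.
\end{align}
Then for every $t>0$,
\begin{align*}
\Hc{\beta,Q}\left(\{x\in Q:|u(x)-c_Q|>t\}\right)\leq2\,l(Q)^\beta\exp(-c_0t/\lambda).
\end{align*}
\end{theorem}

The next result shows that the exponent in \eqref{main_ineq} is of optimal order for each pair $(\beta,d)$. It also shows that, while the spherical content can be used when $\beta=d$, it does not admit absolute constants in the whole range, whether one normalizes by $l(Q)^\beta$ or by $\Hc{\beta}(Q)$.

\begin{proposition}\label{examples}
Let $Q_0=[0,1)^d$.
\begin{enumerate}
\item For every $\beta\in(0,d]$ there is $u$ with $\nstar{u}\leq4$ and $\Hc{\beta,Q_0}(\{u>t\})\geq e^{-t}$ for all $t>0$. Hence \eqref{main_ineq} fails for $c>4$, whatever constant replaces the factor $2$.
\item Let $d\geq2$. The function $u(x)=x_1$ satisfies $\Hc{1}(\{|u-b|>1/4\})\geq\sqrt{d-1}$ for every $b\in\R$.
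\item Let $d\geq2$. There is a bounded continuous $u$ such that
\begin{align*}
\sup_{Q\subset Q_0}\inf_{b\in\R}\frac{1}{\Hc{1}(Q)}\int_Q|u-b|\,d\Hc{1}\leq\frac{3}{\sqrt d},\qquad\inf_{b\in\R}\frac{\Hc{1}(\{|u-b|>1/4\})}{\Hc{1}(Q_0)}\geq\frac{1}{\sqrt d}.
\end{align*}
\end{enumerate}
\end{proposition}

The obstacle to Theorem \ref{main} is that the martingale of dyadic averages can make large jumps of small probability. We measure its increments in a negative Sobolev norm, in which such jumps are negligible by the logarithmic Sobolev inequality. The main point is then that these weaker norms still control the variance, provided the dyadic grids are replaced by a random nested sequence of grids which stays away from any given coordinate hyperplane with probability bounded below. Translated grids are not available, since every cell must lie in $Q$, so we randomize the number of subdivisions instead.

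Several ingredients have well-known antecedents. Averaging over grids goes back to J. Garnett and P. Jones \cite{GJ}, and random grids to F. Nazarov, S. Treil, and A. Volberg \cite{NTV}. Fourier analysis in $L^2$ as a route to dimension-free bounds is familiar from J. Bourgain's work \cite{Bourgain}, and the logarithmic gain for functions of small support from M. Talagrand's \cite{Talagrand}. The reduction of \eqref{jn} to a comparison of two level sets appears in \cite{CSS}.

We have not optimized the constants, and those we obtain are very small. In particular, we do not reach Str\"omberg's range $s<1/2$ in Theorem \ref{stromberg}. Nor do we settle the geometric Question A of \cite{CSS}, which was proposed there as a sufficient condition for Corollary \ref{classical}. We also leave the following

\begin{openquestion}
Does Theorem \ref{main} hold for $\beta<d$ if, in both the semi-norm and the conclusion, the content is defined by coverings with arbitrary cubes parallel to $Q_0$?
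\end{openquestion}

The paper is organized as follows. Section \ref{prelim} fixes notation and introduces the negative Sobolev semi-norms. In Section \ref{chains} we construct the random chain and prove lower and upper bounds for the associated square function. In Section \ref{mainresult} we prove Theorem \ref{stromberg} and deduce Theorem \ref{main} and its corollaries. Section \ref{optimality} contains the proof of Proposition \ref{examples}.

\section{Preliminaries}\label{prelim}
Cubes are half-open with sides parallel to the axes. The letter $C$ denotes an absolute constant which may change from line to line. The content $\Hc{\beta,Q}$ is monotone and countably subadditive, $\Hc{\beta,Q}(Q)\leq l(Q)^\beta$, and $\Hc{\beta,Q}(E)\leq\Hc{\beta,R}(E)$ when $E\subset R\in\mathcal{D}(Q)$. Since $\beta\leq d$, measurable sets $E\subset Q$ satisfy
\begin{align}\label{leb}
\frac{|E|}{|Q|}\leq\frac{\Hc{\beta,Q}(E)}{l(Q)^\beta},
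\end{align}
with equality when $\beta=d$.

In the rest of this section and in the next, $Q=[0,1)^d$, and $\|\cdot\|$ is the norm of $L^2(Q)$. For $\phi\in W^{1,2}((0,1)^d)$ we have
\begin{align}\label{lsi}
\|\phi-\phi_Q\|^2\leq\frac{1}{2\pi}\|\nabla\phi\|^2,\qquad\operatorname{Ent}(\phi^2)\vcentcolon=\int_Q\phi^2\log\frac{\phi^2}{\|\phi\|^2}\,dx\leq\frac1\pi\|\nabla\phi\|^2.
\end{align}
Indeed, for the standard Gaussian measure these inequalities hold with constants $1$ and $2$, the second by the theorem of L. Gross \cite{Gross}. Applying the Gaussian distribution function to each coordinate gives a $(2\pi)^{-1/2}$-Lipschitz map which carries that measure to the Lebesgue measure on $Q$.

For $M\in\mathbb{N}$, let $\mathcal{G}_M$ be the partition of $Q$ into $M^d$ cubes of side $1/M$, which we call cells, and let $E_Mf\vcentcolon=\sum_{T\in\mathcal{G}_M}f_T\chi_T$. The interior walls of this grid are at the positions
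\begin{align*}
W_M\vcentcolon=\{j/M:0<j<M\}.
\end{align*}
Note that $W_1=\emptyset$, and we set $\dist(x,\emptyset)=+\infty$. Let $H_M$ be the space of functions which belong to $W^{1,2}$ in the interior of each cell, with gradients taken cell by cell. For $v\in L^2(Q)$ define the semi-norm
\begin{align*}
[v]_M\vcentcolon=\sup\Big\{\int_Qv\,(\phi-E_M\phi)\,dx:\phi\in H_M,\ \|\nabla\phi\|\leq M\Big\}.
\end{align*}

\begin{lemma}\label{seminorm}
Let $v\in L^2(Q)$ and $M\in\mathbb{N}$.
\begin{enumerate}
\item $[v]_M\leq\|v\|$ and $[v]_M=[v-E_Mv]_M$.
\item If $M$ divides $M'$ and $E_{M'}v=0$, then $[v]_M\leq(M/M')[v]_{M'}$.
\item If $\delta\in(0,1)$ and $|\{v\neq0\}\cap T|\leq\delta|T|$ for every $T\in\mathcal{G}_M$, then
\begin{align*}
[v]_M^2\leq\frac{\|v\|^2}{\log(1/\delta)}.
\end{align*}
\end{enumerate}
\end{lemma}

\begin{proof}
The inequality in (1) follows from the Poincar\'e inequality in \eqref{lsi}, rescaled to each cell, and the identity is clear. For (2), observe that $H_M\subset H_{M'}$ and
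\begin{align*}
\int_Qv\,(\phi-E_M\phi)=\int_Qv\phi=\int_Qv\,(\phi-E_{M'}\phi)\leq[v]_{M'}\frac{\|\nabla\phi\|}{M'}.
\end{align*}
For (3), let $S\subset Q$ with $|S|\leq\delta$, and let $\phi\in W^{1,2}((0,1)^d)$ have mean zero. We apply the entropy inequality $\int\phi^2\psi\leq\operatorname{Ent}(\phi^2)+\|\phi\|^2\log\int e^\psi$ to $\psi=\log(1/\delta)\chi_S$, for which $\int e^\psi\leq2$. By \eqref{lsi},
\begin{align*}
\log(1/\delta)\int_S\phi^2\leq\Big(\frac1\pi+\frac{\log2}{2\pi}\Big)\|\nabla\phi\|^2\leq\|\nabla\phi\|^2.
\end{align*}
Rescaling to each cell and summing, we find for $\phi\in H_M$ that
\begin{align*}
\log(1/\delta)\int_{\{v\neq0\}}|\phi-E_M\phi|^2\leq M^{-2}\|\nabla\phi\|^2.
\end{align*}
The Cauchy--Schwarz inequality now gives (3).
\end{proof}

\section{Square Functions along Chains of Grids}\label{chains}
A \emph{chain} is an infinite sequence of integers $1=M_0<M_1<\cdots$, each of which divides the next. The grids of a chain are nested, so that $(E_{M_j}f)_j$ is a martingale which converges to $f$ in $L^2(Q)$. In this section we estimate $\sum_j[f]_{M_j}^2$ from below for a suitable random chain, and from above for every chain.

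We begin with an arithmetic lemma. Write $\langle y\rangle\vcentcolon=\dist(y,\mathbb{Z})$ and fix $\kappa\vcentcolon=1/100$.

\begin{lemma}\label{multiplier}
There is an absolute constant $c_1>0$ with the following property. Let $N\geq1$ and $J\geq2$ be integers, let $L=NJ$, and let $n$ be uniformly distributed among the integers in $(L,2L]$ which are coprime to $N$. If $\langle y\rangle\geq\kappa/L$, then $\Pb(\langle ny\rangle\geq c_1)\geq c_1$.
\end{lemma}

\begin{proof}
Write $n=v+N\tau$, where $v$ is uniform among the integers in $[1,N]$ coprime to $N$, $\tau$ is uniform in $\{J,\dots,2J-1\}$, and the two are independent. We claim that
\begin{align}\label{cosine}
\Ex\cos(2\pi ny)\leq\cos(\pi\kappa/2).
\end{align}

Suppose first that $z\vcentcolon=\langle Ny\rangle\geq\kappa/J$. By independence,
\begin{align*}
\Ex\cos(2\pi ny)\leq\big|\Ex e^{2\pi i\tau Ny}\big|=\frac{|\sin(\pi Jz)|}{J\sin(\pi z)}.
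\end{align*}
For $z\geq1/J$ the right-hand side is at most $1/(2Jz)\leq1/2$. On $(0,1/J]$ it is a decreasing function of $z$, so for $\kappa/J\leq z\leq1/J$ it is at most
\begin{align*}
\frac{\sin(\pi\kappa)}{J\sin(\pi\kappa/J)}\leq\frac{\sin(\pi\kappa)}{2\sin(\pi\kappa/2)}=\cos(\pi\kappa/2).
\end{align*}

Suppose instead that $\langle Ny\rangle<\kappa/J$, so that $|y-b/N|<\kappa/L$ for an integer $b$. By hypothesis $b/N$ is not an integer, so its reduced denominator $q$ is at least $2$. As $q$ divides $N$, the residue of $n$ modulo $q$ is uniform among the reduced residues. The sum of the primitive $q$-th roots of unity is $\mu(q)$ \cite[\S16.6]{HW}, and therefore $\Ex\cos(2\pi nb/N)=\mu(q)/\varphi(q)\leq1/2$, where $\mu$ and $\varphi$ are the functions of M\"obius and Euler. Since $n\leq2L$, we obtain $\Ex\cos(2\pi ny)\leq1/2+4\pi\kappa<\cos(\pi\kappa/2)$. This proves \eqref{cosine}.

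Finally, $\Ex(1-\cos(2\pi ny))\leq2\pi^2c_1^2+2\,\Pb(\langle ny\rangle\geq c_1)$, and by \eqref{cosine} the conclusion holds when $c_1$ is small enough.
\end{proof}

\begin{lemma}\label{randomchain}
There exist an absolute constant $A\geq2$ and a random chain with the following property. For every integer $k\geq0$ and every $x\in[0,1]$, with probability at least $1/A$ the chain contains an integer $M$ such that
\begin{align*}
2^k/A\leq M\leq A2^k\qquad\text{and}\qquad\dist(x,W_M)\geq2^{-k}/A.
\end{align*}
\end{lemma}

\begin{proof}
\emph{Construction.} Choose independently and uniformly an integer $a\in[256,4096)$ and a prime $p\in\{2,3\}$. For $m\geq0$ put $k_m\vcentcolon=16^ma$ and $N_m\vcentcolon=(8m+8)!$, so that
\begin{align*}
\log_2N_m\leq(8m+8)^2\leq64\cdot16^m\leq k_m/4.
\end{align*}
The chain starts with $P_0=1$. Suppose it has been constructed up to an element $P_m\leq2^{k_m/10}$. Set
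\begin{align*}
J_m\vcentcolon=\Big\lfloor\frac{2^{k_m}}{P_mN_m}\Big\rfloor\geq2^{k_m/2},\qquad L_m\vcentcolon=N_mJ_m,
\end{align*}
and note that $2^{k_m-1}\leq P_mL_m\leq2^{k_m}$. Given the previous choices, choose $n_m$ uniformly among the integers in $(L_m,2L_m]$ coprime to $N_m$. Append to the chain the integers
\begin{align*}
P_mn_mp^i,\qquad0\leq i\leq\lfloor k_m/8\rfloor,
\end{align*}
and call the last of them $P_{m+1}$. Then $P_{m+1}\leq2^{k_m+1}3^{k_m/8}\leq2^{k_{m+1}/10}$, so the construction continues.

\emph{Choice of $M$.} For $k<256$ we take $M=1$, which is admissible if $A\geq2^{256}$. For $k\geq256$, choose $m$ with $256\cdot16^m\leq k<4096\cdot16^m$. In the rest of the proof we condition on the event $a=\lfloor k/16^m\rfloor$, which has probability $1/3840$. Then $0\leq k-k_m<k_m/256$. Let $i$ be the largest integer with $p^i\leq2^{k-k_m}$, and put
\begin{align*}
M'\vcentcolon=P_mp^i,\qquad M\vcentcolon=M'n_m.
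\end{align*}
Then $M$ belongs to the chain, and
\begin{align*}
M'\leq2^{k/3},\qquad2^k/6\leq M'L_m\leq2^k,\qquad2^k/6\leq M\leq2^{k+1}.
\end{align*}
If $x$ is within $2^{-k-2}$ of $0$ or $1$, then $\dist(x,W_M)\geq2^{-k-2}$ and we are done. So assume $2^{-k-2}<x<1-2^{-k-2}$.

\emph{The exceptional event.} We claim that $B\vcentcolon=\{\langle M'x\rangle<\kappa/L_m\}$ has probability at most $3/4$. On $B$ there is an integer $b$ with
\begin{align*}
|x-b/M'|<6\kappa2^{-k}<2^{-k-2}.
\end{align*}
The fraction $b/M'$ is not an integer, and its denominator is at most $2^{k/3}$. Two distinct fractions with such denominators differ by at least $2^{-2k/3}$, so the value of $b/M'$ is determined by $x$ and $k$. Taking a prime factor of its reduced denominator, we obtain a non-random prime $p'$ which divides $M'$ on $B$.

Now $M'$ is the product of $n_0,\dots,n_{m-1}$ and a power of $p$, and $\Pb(p=p')\leq1/2$. If $p'\leq8j+8$, then $p'$ divides $N_j$ and so does not divide $n_j$. There are fewer than $p'/8$ other indices $j\geq0$. For each of them $p'$ is coprime to $N_j$, and writing $n_j=v+N_j\tau$ as in Lemma \ref{multiplier} we see that $p'$ divides $n_j$ with conditional probability at most $1/p'+1/J_j$. Consequently
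\begin{align*}
\Pb(B)\leq\frac12+\frac18+\sum_{j\geq0}2^{-k_j/2}\leq\frac34.
\end{align*}

The event $B$ is determined by the choices made before $n_m$. Off $B$, Lemma \ref{multiplier} with $y=M'x$ shows that $\langle Mx\rangle\geq c_1$ with conditional probability at least $c_1$, and in that case $\dist(x,W_M)\geq c_1/M\geq c_12^{-k-1}$. The lemma follows with $A$ large enough.
\end{proof}

We can now prove the lower bound, which holds for arbitrary functions.

\begin{theorem}\label{lower}
Let $(M_j)$ be the random chain of Lemma \ref{randomchain}. For every $d$ and every $f\in L^2(Q)$,
\begin{align*}
\|f-f_Q\|^2\leq C\,\Ex\sum_{j=0}^\infty[f]_{M_j}^2.
\end{align*}
\end{theorem}

\begin{proof}
Let $\rho_M$ be the probability that $M$ belongs to the chain, and let $I_k$ be the set of integers in $[2^k/A,A2^k]$. Successive elements of a chain have ratio at least $2$, so $\sum_{M\in I_k}\rho_M\leq C$.

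The functions $e_\nu(x)=\prod_i\cos(\pi\nu_ix_i)$, $\nu\in\{0,1,2,\dots\}^d$, form an orthogonal basis of $L^2(Q)$. For $k\geq0$, let $g_k$ be the projection of $f$ onto the span of those $e_\nu$ with $2^k\leq|\nu|<2^{k+1}$, where $|\nu|$ is the Euclidean norm. It suffices to prove
\begin{align}\label{band}
\|g_k\|^2\leq C\sum_{M\in I_k}\rho_M[f]_M^2.
\end{align}
Indeed, $\|f-f_Q\|^2=\sum_k\|g_k\|^2$, each $M$ lies in at most $C$ of the sets $I_k$, and $\sum_M\rho_M[f]_M^2=\Ex\sum_j[f]_{M_j}^2$.

Fix $k$, write $g=g_k$, and let $w$ be the element of the same span with $-\Delta w=g$. Denote by $\nabla^rw$ the array of the $d^r$ derivatives of order $r$. By orthogonality, $\|\nabla^rw\|^2=\sum_\nu(\pi|\nu|)^{2r}\|w_\nu e_\nu\|^2$, where $w_\nu$ are the coefficients of $w$. Hence
\begin{align}\label{bernstein}
\|\nabla^rw\|\leq C2^{(r-2)k}\|g\|,\qquad r=1,2,3.
\end{align}

\emph{A partition of unity.} For $M\in I_k$, choose a smooth $\eta_M:[0,1]\to[0,1]$ which vanishes on $W_M$, equals $1$ where $\dist(\cdot,W_M)\geq2^{-k}/A$, and satisfies $|\eta_M^{(r)}|\leq C2^{rk}$ for $r\leq2$. By Lemma \ref{randomchain}, the function $\omega\vcentcolon=\sum_{M\in I_k}\rho_M\eta_M$ is at least $1/A$ on $[0,1]$. Therefore the functions $\theta_M\vcentcolon=\eta_M/\omega$ satisfy
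\begin{align}\label{theta}
\sum_{M\in I_k}\rho_M\theta_M=1,\qquad\theta_M=0\text{ on }W_M,\qquad|\theta_M^{(r)}|\leq C2^{rk}\quad(r=0,1,2).
\end{align}
Define
\begin{align*}
G_M\vcentcolon=-\sum_{i=1}^d\partial_i\big(\theta_M(x_i)\,\partial_iw\big).
\end{align*}
Then $\sum_{M\in I_k}\rho_MG_M=g$. Moreover, $\theta_M(x_i)\partial_iw$ vanishes when $x_i\in W_M$ by \eqref{theta}, and when $x_i\in\{0,1\}$ because $w$ is a cosine polynomial. Thus $G_M$ has integral zero on each cell of $\mathcal{G}_M$, that is, $E_MG_M=0$.

\emph{The gradient of $G_M$.} We claim that
\begin{align}\label{gradient}
\|\nabla G_M\|\leq C2^k\|g\|.
\end{align}
Write $\theta=\theta_M$ and $\Lambda_iv\vcentcolon=\partial_i(\theta(x_i)\partial_iv)$, so that
\begin{align*}
-\partial_hG_M=\partial_h\Lambda_hw+\sum_{i\neq h}\Lambda_i\partial_hw,\qquad h=1,\dots,d.
\end{align*}
By \eqref{theta}, the first term satisfies
\begin{align*}
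\|\partial_h\Lambda_hw\|^2\leq C\big(2^{4k}\|\partial_hw\|^2+2^{2k}\|\partial_h^2w\|^2+\|\partial_h^3w\|^2\big).
\end{align*}
For the second, put $v=\partial_hw$ and let $i,j,h$ be distinct. Then $\partial_iv$ vanishes when $x_i\in\{0,1\}$, and $\partial_i\partial_jv$ vanishes when $x_j\in\{0,1\}$. Integrating by parts in $x_i$ and then in $x_j$ gives
\begin{align*}
\int_Q\Lambda_iv\,\Lambda_jv\,dx=\int_Q\theta(x_i)\theta(x_j)(\partial_i\partial_jv)^2\,dx\leq C\|\partial_i\partial_jv\|^2.
\end{align*}
The diagonal terms satisfy $\|\Lambda_iv\|^2\leq C(2^{2k}\|\partial_iv\|^2+\|\partial_i^2v\|^2)$. Expanding the square, we obtain
\begin{align*}
\Big\|\sum_{i\neq h}\Lambda_i\partial_hw\Big\|^2\leq C\big(2^{2k}\|\nabla\partial_hw\|^2+\|\nabla^2\partial_hw\|^2\big).
\end{align*}
Summing over $h$,
\begin{align*}
\|\nabla G_M\|^2\leq C\big(2^{4k}\|\nabla w\|^2+2^{2k}\|\nabla^2w\|^2+\|\nabla^3w\|^2\big),
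\end{align*}
and \eqref{gradient} follows from \eqref{bernstein}.

\emph{Conclusion.} Using $E_MG_M=0$, \eqref{gradient}, and $M\geq2^k/A$, we find
\begin{align*}
\|g\|^2=\int_Qfg=\sum_{M\in I_k}\rho_M\int_Qf\,(G_M-E_MG_M)\leq C\|g\|\sum_{M\in I_k}\rho_M[f]_M.
\end{align*}
Since $\sum_{M\in I_k}\rho_M\leq C$, the Cauchy--Schwarz inequality yields \eqref{band}.
\end{proof}

The upper bound is where the mean oscillation enters.

\begin{theorem}\label{upper}
Let $\epsilon\in(0,1)$, and let $f:Q\to[0,1]$ be measurable with
\begin{align}\label{smallosc}
\int_T|f-f_T|\,dx\leq\epsilon|T|\qquad\text{for every subcube }T\subset Q.
\end{align}
Then for every chain $(M_j)$,
\begin{align*}
\sum_{j=0}^\infty[f]_{M_j}^2\leq40\sqrt\epsilon\int_Qf\,dx+\frac{16}{\log(1/\epsilon)}\|f-f_Q\|^2.
\end{align*}
\end{theorem}

\begin{proof}
Let $X_j\vcentcolon=E_{M_j}f$ and $D_j\vcentcolon=X_{j+1}-X_j$, so that $f-X_j=\sum_{i\geq j}D_i$ in $L^2(Q)$ and $\sum_j\|D_j\|^2=\|f-f_Q\|^2$. Parts (1) and (2) of Lemma \ref{seminorm} give $[f]_{M_j}\leq\sum_{i\geq j}2^{j-i}[D_i]_{M_i}$. By Young's inequality for sequences,
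\begin{align}\label{young}
\sum_j[f]_{M_j}^2\leq4\sum_j[D_j]_{M_j}^2.
\end{align}
Put $\delta\vcentcolon=\sqrt\epsilon$ and split $D_j=D_j'+D_j''$, where $D_j'\vcentcolon=D_j\chi_{\{|D_j|\leq\delta\}}$.

\emph{Large jumps.} For $T\in\mathcal{G}_{M_j}$ we have $\int_T|D_j|\leq\int_T|f-f_T|\leq\epsilon|T|$, so $|\{D_j''\neq0\}\cap T|\leq\delta|T|$. Part (3) of Lemma \ref{seminorm} then gives
\begin{align}\label{large}
\sum_j[D_j'']_{M_j}^2\leq\frac{2}{\log(1/\epsilon)}\|f-f_Q\|^2.
\end{align}

\emph{Small jumps.} Consider the maximal cells $R\in\bigcup_j\mathcal{G}_{M_j}$ with $f_R>\delta$. They are disjoint, so $\sum_R|R|\leq\delta^{-1}\int_Qf$. Every cell of $\mathcal{G}_{M_j}$ on which $X_j>\delta$ is contained in one of them. By orthogonality of the martingale differences on each $R$, and since $|f-f_R|\leq1$,
\begin{align*}
\sum_j\int_{\{X_j>\delta\}}D_j^2\leq\sum_R\int_R|f-f_R|^2\leq\epsilon\sum_R|R|\leq\delta\int_Qf.
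\end{align*}
Next, let $\Phi(y)=y^2$ for $0\leq y\leq2\delta$ and $\Phi(y)=4\delta y-4\delta^2$ for $y\geq2\delta$. This function is convex and $C^1$, with $0\leq\Phi(y)\leq4\delta y$. The quantity
\begin{align*}
\Phi(X_{j+1})-\Phi(X_j)-\Phi'(X_j)D_j
\end{align*}
is non-negative, and it equals $D_j^2$ where $X_j\leq\delta$ and $|D_j|\leq\delta$. Since $\int_Q\Phi'(X_j)D_j=0$, integration and summation give
\begin{align*}
\sum_j\int_{\{X_j\leq\delta\}}(D_j')^2\leq\sup_j\int_Q\Phi(X_j)\leq4\delta\int_Qf.
\end{align*}
Thus $\sum_j[D_j']_{M_j}^2\leq\sum_j\|D_j'\|^2\leq5\delta\int_Qf$. Together with \eqref{young} and \eqref{large}, this proves the theorem.
\end{proof}

Combining Theorems \ref{lower} and \ref{upper}, and absorbing the last term when $\epsilon$ is small, we arrive at

\begin{corollary}\label{variance}
There are absolute constants $\epsilon_0,C_1>0$ such that, if $0<\epsilon\leq\epsilon_0$ and $f:Q\to[0,1]$ satisfies \eqref{smallosc}, then
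\begin{align*}
\|f-f_Q\|^2\leq C_1\sqrt\epsilon\int_Qf\,dx.
\end{align*}
\end{corollary}

\section{Main Result and its Consequences}\label{mainresult}
Fix an absolute constant $K\geq8$ so large that $\epsilon\vcentcolon=4/K$ satisfies $\epsilon\leq\epsilon_0$ and $2C_1\sqrt\epsilon\leq1/16$, and set $s\vcentcolon=1/K$. We first compare two level sets in Lebesgue measure, and then in content.

\begin{lemma}\label{lebstep}
Suppose that $u$ satisfies the hypotheses of Theorem \ref{stromberg} with $\lambda=1$. If $T\subset Q$ is a cube, $t\in\R$, and $|\{u>t\}\cap T|\leq|T|/2$, then
\begin{align*}
|\{u>t+K\}\cap T|\leq\tfrac1{16}|\{u>t\}\cap T|.
\end{align*}
\end{lemma}

\begin{proof}
By translation and dilation we may take $T=[0,1)^d$. Let $\psi(y)\vcentcolon=\min\{1,(y-t)_+/K\}$ and $f\vcentcolon=\psi\circ u$. For each cube $R\subset T$, \eqref{js} and \eqref{leb} show that $|f-\psi(c_R)|\leq1/K$ outside a subset of $R$ of measure at most $s|R|$. Hence
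\begin{align*}
\int_R|f-f_R|\leq2\int_R|f-\psi(c_R)|\leq\epsilon|R|.
\end{align*}
As $f$ vanishes on at least half of $T$, the Cauchy--Schwarz inequality gives $f_T^2\leq\frac12\int_Tf^2$. By Corollary \ref{variance},
\begin{align*}
|\{u>t+K\}\cap T|\leq\int_Tf^2\leq2\int_T|f-f_T|^2\leq\frac1{16}\int_Tf\leq\frac1{16}|\{u>t\}\cap T|.&\qedhere
\end{align*}
\end{proof}

\begin{lemma}\label{contentstep}
Suppose that $u$ satisfies the hypotheses of Theorem \ref{stromberg} with $\lambda=1$ and $Q=[0,1)^d$. Then for every $t\geq c_Q+1$,
\begin{align*}
\Hc{\beta,Q}(\{u>t+K+2\})\leq\tfrac12\Hc{\beta,Q}(\{u>t\}).
\end{align*}
\end{lemma}

\begin{proof}
By \eqref{js}, the set $\{u>t\}$ has content at most $s\leq1/8$. Let $\{Q_i\}\subset\mathcal{D}(Q)$ be any disjoint cover of it with $S\vcentcolon=\sum_il(Q_i)^\beta<1/2$. It suffices to show that $\{u>t+K+2\}$ has content at most $S/2$.

Put $U\vcentcolon=\bigcup_iQ_i$, and let $\mathcal{R}$ be the family of maximal cubes $R\in\mathcal{D}(Q)$ with $|U\cap R|>|R|/2$. These cubes are disjoint, each $Q_i$ is contained in one of them, and $Q\notin\mathcal{R}$ because $|U|\leq S$. Since $\beta\leq d$, each $R\in\mathcal{R}$ satisfies
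\begin{align*}
l(R)^\beta=|R|\,l(R)^{\beta-d}\leq2\sum_{Q_i\subset R}|Q_i|\,l(R)^{\beta-d}\leq2\sum_{Q_i\subset R}l(Q_i)^\beta.
\end{align*}
Therefore $\sum_{R\in\mathcal{R}}l(R)^\beta\leq2S$.

Let $\mathcal{R}'$ consist of those $R\in\mathcal{R}$ with $c_R>t+K+1$. By \eqref{js} and \eqref{leb}, we have $u>t+K$ on at least half of each such cube. Fix $n\geq0$, and let $T\in\mathcal{D}(Q)$ be a cube of side $2^{-n}$ which is not contained in a member of $\mathcal{R}$. Then $|\{u>t\}\cap T|\leq|U\cap T|\leq|T|/2$, and $\{u>t\}\cap T$ is covered by the members of $\mathcal{R}$ strictly contained in $T$. Lemma \ref{lebstep} gives
\begin{align*}
\sum_{R\in\mathcal{R}',\,R\subset T}|R|\leq2|\{u>t+K\}\cap T|\leq\frac18\sum_{R\in\mathcal{R},\,R\subset T}|R|.
\end{align*}
Every $R\in\mathcal{R}$ with $l(R)<2^{-n}$ lies in exactly one such $T$, so
\begin{align}\label{levels}
\sum_{R\in\mathcal{R}',\,l(R)<2^{-n}}|R|\leq\frac18\sum_{R\in\mathcal{R},\,l(R)<2^{-n}}|R|.
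\end{align}
Set $b_0\vcentcolon=2^{d-\beta}$ and $b_n\vcentcolon=2^{(n+1)(d-\beta)}-2^{n(d-\beta)}\geq0$ for $n\geq1$. For $R\in\mathcal{R}$, the sum of the $b_n$ over those $n\geq0$ with $l(R)<2^{-n}$ equals $l(R)^{\beta-d}$. Multiplying \eqref{levels} by $b_n$ and summing over $n$, we obtain
\begin{align*}
\sum_{R\in\mathcal{R}'}l(R)^\beta\leq\frac18\sum_{R\in\mathcal{R}}l(R)^\beta.
\end{align*}

Finally, if $R\in\mathcal{R}\setminus\mathcal{R}'$, then $|u-c_R|>1$ on $\{u>t+K+2\}\cap R$, so this set has content at most $s\,l(R)^\beta$. By subadditivity,
\begin{align*}
\Hc{\beta,Q}(\{u>t+K+2\})\leq\Big(s+\frac18\Big)\sum_{R\in\mathcal{R}}l(R)^\beta\leq\frac S2.&\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{stromberg}]
We may assume that $\lambda=1$ and $Q=[0,1)^d$. Iterating Lemma \ref{contentstep} for $u$ and for $-u$, we get
\begin{align*}
\Hc{\beta,Q}\left(\{|u-c_Q|>1+n(K+2)\}\right)\leq2s\,2^{-n},\qquad n=0,1,2,\dots
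\end{align*}
For $t\geq1$, the choice $n=\lfloor(t-1)/(K+2)\rfloor$ bounds the content of $\{|u-c_Q|>t\}$ by $8s\,2^{-t/(K+2)}\leq2^{-t/(K+2)}$. For $t<1$ this content is at most $1\leq2\cdot2^{-t/(K+2)}$. The theorem follows with $c_0=(\log2)/(K+2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For each subcube $R$ of $Q$ other than $Q$ itself, choose $c_R$ satisfying the analogue of \eqref{cQ}. Chebyshev's inequality shows that \eqref{js} holds with $\lambda=2\nstar{u}/s$. Theorem \ref{stromberg} then gives \eqref{main_ineq} with $c=sc_0/2$.
\end{proof}

\subsection{Consequences}

\begin{proof}[Proof of Corollary \ref{classical}]
When $\beta=d$ the Choquet integral of a non-negative measurable function is its Lebesgue integral. Thus $\|u\|_{BMO^d_*(Q_0)}\leq\|u\|_{BMO(Q_0)}$, and $c_Q=u_Q$ satisfies \eqref{cQ} because $\int_Q|u-u_Q|\leq2\int_Q|u-b|$ for every $b\in\R$. Now apply Theorem \ref{main}.
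\end{proof}

\begin{proof}[Proof of Corollary \ref{integrability}]
By \eqref{main_ineq} and the definition of the Choquet integral, the first quantity is at most $1+2\int_1^\infty t^{-2}\,dt=3$. Likewise, the second is at most $(2\Gamma(p+1))^{1/p}\nstar{u}/c$, and $\Gamma(p+1)\leq p^p$ for $p\geq1$.
\end{proof}

\section{Optimality and the Spherical Content}\label{optimality}

\begin{proof}[Proof of Proposition \ref{examples}]
For an integer $0\leq h<d$, let $v(x)\vcentcolon=\max_{i>h}x_i$. On a cube $R=a+[0,l)^d\subset Q_0$ we have $v(a)\leq v<v(a)+l$. Hence, for $\gamma>0$, the function
\begin{align*}
F\vcentcolon=\gamma\log\frac{v(a)+l}{v}
\end{align*}
is non-negative on $R$. If $v(a)\geq l$, then $F\leq\gamma\log2$ on $R$. If $v(a)<l$, then for $t>0$,
\begin{align}\label{tube}
\{x\in R:F(x)>t\}\subset\{x\in R:x_i-a_i<2le^{-t/\gamma}\text{ for all }i>h\}.
\end{align}

(1) Take $h=\lceil\beta\rceil-1$, $\gamma=\beta-h\in(0,1]$, and $u=-\gamma\log v$. We put $u=0$ on the face $\{v=0\}$, which has content zero. Off this face, $u$ differs from $F$ by a constant on $R$. If $2e^{-t/\gamma}\leq1$, choose $n\geq0$ with $2e^{-t/\gamma}\leq2^{-n}<4e^{-t/\gamma}$. The set in \eqref{tube} is covered by $2^{nh}$ cubes of $\mathcal{D}(R)$ of side $2^{-n}l$, so its content is at most $2^{-n\gamma}l^\beta\leq4e^{-t}l^\beta$. This bound is trivial for the remaining values of $t$. It follows that $\nstar{u}\leq4$.

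For the lower bound, let $r=e^{-t/\gamma}$, and let $\sigma$ be $r^{\gamma-1}$ times the $(h+1)$-dimensional Lebesgue measure on $[0,1)^h\times(0,r)\times\{0\}^{d-h-1}$, a subset of $\{u>t\}$. A cube of side $l$ has $\sigma$-measure at most $r^{\gamma-1}l^h\min\{l,r\}\leq l^\beta$. Thus $\Hc{\beta,Q_0}(\{u>t\})\geq\sigma(Q_0)=e^{-t}$.

(2) With the normalization of \cite{CS}, $\Hc{1}(E)$ is the infimum of the sums of the diameters of balls covering $E$. The content of a rectangular box, possibly degenerate, is therefore its diameter: one ball gives the upper bound, and projection onto a diagonal gives the lower bound. For every $b$, the set $\{|x_1-b|>1/4\}$ contains a slice $\{x\in Q_0:x_1=\text{const}\}$, whose diameter is $\sqrt{d-1}$.

(3) Take $h=1$, $\gamma=1/\sqrt d$, and $u=\min\{1,-\gamma\log v\}$, with $u=1$ where $v=0$. On $R$, the constant $b=\min\{1,-\gamma\log(v(a)+l)\}$ satisfies $0\leq u-b\leq\min\{1,F\}$. If $v(a)\geq l$, then $\int_R|u-b|\,d\Hc{1}\leq\gamma\sqrt d\,l\log2\leq l$. Otherwise \eqref{tube} gives
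\begin{align*}
\int_R|u-b|\,d\Hc{1}\leq\int_0^1l\big(1+2\sqrt d\,e^{-t/\gamma}\big)\,dt\leq3l.
\end{align*}
Since $\Hc{1}(R)=\sqrt d\,l$, this is the first inequality. For the second, each of the sets $\{u=1\}$ and $\{u<1/4\}$ contains a unit segment parallel to the $x_1$-axis, and for every $b\in\R$ one of these sets is contained in $\{|u-b|>1/4\}$.
\end{proof}

\end{document}
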